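\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\begin{document}
\title[Large deviations for stochastic thin-film equations]{Large deviations for a class of stochastic thin-film equations: matching bounds beyond film rupture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For mobility exponents $n\in(\frac12,3)$, we prove a large deviation principle for one-dimensional stochastic thin-film equations in the joint limit of vanishing temperature, correlation length, and interface potential. The upper and lower bounds match on all continuous paths, including those with rupture and moving contact lines. The rate function is the Freidlin--Wentzell action on paths with zero contact angle. For $n\in[2,3)$ and Stratonovich noise, the potential may be arbitrarily weak. Here we use the nonnegativity of $\int(u^{n-2}u_x)_xu_{xx}\,dx$, by which Gr\"un and Klein control It\^o-corrections. The lower bound needs no uniqueness for the controlled equation. It rests on an approximation of finite-action paths by strictly positive ones, which is obtained from an oscillation lemma on a path-dependent covering of space-time. As an application, we determine the exponential rate of the probability that a flat film ruptures.
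\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study rare events for stochastic thin-film equations of the class
\begin{equation}\label{eq:stfe}
\begin{split}
du={}&-\big(u^n(u_{xx}-F'(u))_x\big)_x\,dt+(1+S)\kappa\,(u^{n-2}u_x)_x\,dt\\
&-\sqrt{2\eps}\,(u^{n/2}dW_K)_x
\end{split}
\end{equation}
under periodic boundary conditions. Here $\eps$ is the temperature, $W_K$ is a cylindrical Wiener process truncated at frequency $K$, $F(u)=c_Fu^{-p}$ is an interface potential, and $\kappa=\frac{n^2}4(2K+1)\eps$. The values $S=-1,0,1$ correspond to It\^o, Stratonovich, and backward It\^o noise. We let $\eps\to0$, $K\to\infty$, and $c_F\to0$. In this limit the noise becomes white, and nothing keeps the film away from the substrate.

Formally, the probability of following a path $u$ is of order $e^{-I(u)/\eps}$, where $I(u)$ is the least value of $\frac14\iint h^2$ among controls $h$ with
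\begin{equation}\label{eq:skeleton}
u_t+(u^nu_{xxx})_x+(u^{n/2}h)_x=0 .
\end{equation}
Gess, Gvalani, Kunick, and Otto \cite{GGKO} use this functional to discuss touch-down, and actions of this type underlie the computations of thermally induced rupture in \cite{SLLG,LSG}. To our knowledge, no large deviation principle has been proved for a stochastic thin-film equation. The aim of this paper is to prove one, with no restriction on the paths.

The deterministic theory of nonnegative solutions goes back to \cite{BF,BBD}, and the stochastic model to \cite{DMS,GMR}. For colored noise, martingale solutions are constructed in \cite{FiG,GG,DGGG,Sau,GK1,GK2}, and well-posedness with a repulsive potential is shown in \cite{AS}. A process with white noise at fixed temperature has recently been obtained from Dirichlet forms \cite{GOS}.

The closest results on large deviations concern second-order equations. Fehrman and Gess \cite{FeG} treat conservative noise in a similar joint limit and prove uniqueness for their controlled equation; see also \cite{GH}. Where such uniqueness is missing, as in \cite{GHW,JSW}, the lower bound is established on a weak--strong uniqueness class only. Equation \eqref{eq:skeleton} has no comparison principle, and no uniqueness theory for $h\in L^2$ is available once $u$ touches zero. Nor does the action behave well under mollification, since it is not convex.

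Our approach builds on two ideas from Gr\"un and Klein \cite{GK1}. The first is that
\begin{equation}\label{eq:Q}
Q[u]:=\int(u^{n-2}u_x)_xu_{xx}\,dx
\end{equation}
is nonnegative and absorbs the singular It\^o-term in the energy balance, however weak the potential is. We turn this into an exponential estimate. For small $S$, we add a logarithmic entropy to the energy, an idea due to Sauerbrey \cite{Sau}.

The second is their oscillation lemma, a refinement of one in \cite{FiG}: on a mesh which is fine relative to the energy, neighboring film heights are comparable. The main new step of this paper is to choose such a mesh in space-time, adapted to the local action of a given path. On each cell the film is then either thin throughout or thick throughout. We replace it on the thin cells by a precursor layer, and we show that the cost of doing so tends to zero. The construction is in the spirit of Lipschitz truncation \cite{AF,KL} and of the adaptive partitions of \cite{BS}. The probabilistic frame, namely exponential martingales and a change of measure, is that of \cite{KOV}.

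The paper is organized as follows. Section~\ref{sec:prelim} contains the hypotheses and Section~\ref{sec:main} the results. In Section~\ref{sec:apriori}, we derive the energy estimate and the upper bound. Section~\ref{sec:approx} is devoted to the approximation by positive paths, and Section~\ref{sec:lower} to the lower bound and the proofs of the main results. Integration-by-parts formulas are collected in Section~\ref{sec:calc}, and a trace estimate in the appendix.

\medskip\noindent
{\bf Notation.} We write $\cO=\mathbb R/\mathbb Z$, $\cO_T=[0,T]\times\cO$, and $E[u]=\frac12\int_\cO u_x^2\,dx$. The norms of $L^2(\cO)$ and $L^2(\cO_T)$ are $\|\cdot\|$ and $\|\cdot\|_T$. We fix a smooth even probability density $\eta$ supported in $[-1,1]$ and set $\eta_s=s^{-1}\eta(\cdot/s)$. Convolutions act in space.

\section{Preliminaries on noise and scaling}\label{sec:prelim}
Let $g_0=1$, and let $g_k=\sqrt2\sin(2\pi kx)$ and $g_{-k}=\sqrt2\cos(2\pi kx)$ for $k\ge1$. We set $W_K=\sum_{|k|\le K}g_k\beta_k$ with independent Brownian motions $\beta_k$. By $\Pi_K$ we denote the orthogonal projection onto the span of these $g_k$. The numbers $n,p,S,T$ are fixed, while $K,c_F,\gamma,\delta$ depend on $\eps$.
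\begin{itemize}
\item[(H1)] $u_0\in H^1(\cO)$ is nonnegative and $\int_\cO u_0\,dx=1$.
\item[(H2)] $p>2$, $c_F>0$, and $\max\{\eps K^5,K^{-1},c_F\}\le\gamma$, where $\gamma\to0$ as $\eps\to0$.
\item[(H3)] One of the following holds:
\begin{itemize}
\item[(a)] $n\in[2,3)$ and $S\ge0$;
\item[(b)] $n\in(\frac12,3)$, $S\in\{-1,0\}$, $p>5$, and $\eps K^5\le c_F^4$.
\end{itemize}
\item[(H4)] The initial value is $u_0^\eps=(1-\delta)u_0+\delta$. Either $\delta=0$ and $\min u_0>0$, or $\bar\delta\le\delta\to0$, where
\[
\ell:=\gamma^{1/(p+3)},\qquad \bar\delta:=\ell^{1/3}+\|u_0-\eta_\ell*u_0\|_{H^1}^{1/2}.
\]
\end{itemize}

\begin{remark}
We always have $\bar\delta\to0$, and $\bar\delta$ is bounded by a positive power of $\gamma$ if $u_0\in H^s$ with $s>1$. So compactly supported $u_0$ are admitted, on a vanishing precursor film. In case (a), there is no lower bound on $c_F$.
\end{remark}

For positive $u\in H^3(\cO)$, we introduce pressure, dissipation, and flux by
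\begin{gather*}
P=-u_{xx}+F'(u),\qquad D[u]=\int_\cO u^nP_x^2\,dx,\\
J_\eps[u]=-u^nP_x-(1+S)\kappa u^{n-2}u_x .
\end{gather*}
The drift in \eqref{eq:stfe} is then $-(J_\eps[u])_x$. We quote the following result from \cite[Theorem~1.6, Proposition~1.8, and Section~1.2]{AS}.

\begin{lemma}\label{lem:AS}
Equation \eqref{eq:stfe} has a unique maximal strictly positive solution $u^\eps$ starting from $u_0^\eps$. Its life time $\tau^*$ is positive, and its paths belong to $C([0,\tau^*);H^1)\cap L^2_{loc}([0,\tau^*);H^3)$. Almost surely on $\{\tau^*<\infty\}$, either $\|u^\eps\|_{H^1}$ or $1/\min u^\eps$ is unbounded on $[0,\tau^*)$. Under (H3)(b), $\tau^*=\infty$ almost surely.
\end{lemma}

Mass is conserved. Positive functions of unit mass take the value $1$, and therefore
\begin{equation}\label{eq:minmax}
\max u\le1+\|u_x\|,\qquad \max u^{1-p/2}\le1+C\|u_x\|\Big(\int_\cO u^{-p}dx\Big)^{1/2}.
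\end{equation}

\section{Solution concept and main result}\label{sec:main}
\begin{definition}\label{def:adm}
A pair $(u,j)$ is called admissible if
\begin{itemize}
\item[i)] $u\in C(\cO_T)\cap L^\infty(0,T;H^1)$ is nonnegative, and $u_{xxx}\in L^2_{loc}(\{u>0\})$,
\item[ii)] $j\in L^2(\cO_T)$ vanishes a.e.\ on $\{u=0\}$, and $u_t+j_x=0$ in the sense of distributions,
\item[iii)] the function $e:=a^2+b^2+u^{n-4}u_x^6$ is integrable, where
\[
a:=u^{-n/2}j,\qquad b:=u^{n/2}u_{xxx}.
\]
On $\{u=0\}$, we set $a=b=e=0$.
\end{itemize}
For $u\in C(\cO_T)$ with $u(0)=u_0$, we define
\[
I(u):=\inf\big\{\tfrac14\|a-b\|_T^2:\ (u,j)\text{ is admissible}\big\},\qquad\inf\emptyset=\infty .
\]
If $u(0)\ne u_0$, we set $I(u)=\infty$.
\end{definition}

An admissible pair solves \eqref{eq:skeleton} with $h=a-b$. By iii), $u^{(n+2)/6}(t)\in W^{1,6}$ for almost every $t$. Hence $u(t,x)\le C(t)|x-x_0|^{5/(n+2)}$ near each zero $x_0$, so the contact angle vanishes.

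\begin{theorem}\label{thm:main}
Assume (H1)--(H4). For small $\eps$, the solution $u^\eps$ is global. The function $I$ has compact sublevel sets in $C(\cO_T)$, and every Borel set $\Gamma\subset C(\cO_T)$ satisfies
\[
-\inf_{\Gamma^\circ}I\le\liminf_{\eps\to0}\eps\log\PP(u^\eps\in\Gamma)\le\limsup_{\eps\to0}\eps\log\PP(u^\eps\in\Gamma)\le-\inf_{\overline\Gamma}I .
\]
Whenever $I(u)$ is finite, it has the gradient-flow form
\begin{equation}\label{eq:EDP}
I(u)=\tfrac12\big(E[u(T)]-E[u_0]\big)+\tfrac14\inf_j\|a\|_T^2+\tfrac14\|b\|_T^2 .
\end{equation}
\end{theorem}

In \cite{GK2}, solutions without potential are constructed by letting $c_F\to0$ at fixed noise. The theorem survives this limit.

\begin{corollary}\label{cor:nopot}
Assume case (a). For fixed small $\eps$ and fixed $K,\gamma,\delta$, the laws of $u^\eps$ are tight as $c_F\to0$. Any family $(\nu_\eps)$ of limit points satisfies the large deviation principle of Theorem~\ref{thm:main}.
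\end{corollary}

\begin{corollary}\label{cor:rupture}
Let $u_0\equiv1$ and $V_T:=\inf\{I(u):\min_{\cO_T}u=0\}$. Then
\[
\lim_{\lambda\to0}\liminf_{\eps\to0}\eps\log\PP\big(\min_{\cO_T}u^\eps\le\lambda\big)
=\lim_{\lambda\to0}\limsup_{\eps\to0}\eps\log\PP\big(\min_{\cO_T}u^\eps\le\lambda\big)=-V_T .
\]
Moreover, $V_T\ge6$ and $\lim_{T\to\infty}V_T=6$.
\end{corollary}

\begin{remark}
The no-slip case $n=3$ is not covered, and we do not claim that the condition $\eps K^5\to0$ is optimal. For $u_0$ with zeros, we do not prove the lower bound when the precursor is thinner than $\bar\delta$.
\end{remark}

\section{Analysis of the stochastic equation}\label{sec:apriori}
\subsection{Exponential energy estimate}
We set
\[
\theta:=\Big(\frac{9(n-2)^2}{4(3-n)(2n-3)}-S\Big)_+\ \text{ in case (a)},\qquad\theta:=0\ \text{ in case (b)}.
\]
The fraction is the threshold for $S$ found in \cite{GK1,GK2}. Let
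\[
\cH[u]:=E[u]+\int_\cO\Psi(u)\,dx,\qquad\Psi(s):=F(s)+\theta\kappa(s-1-\log s).
\]
Since $\kappa\le C\gamma$, hypothesis (H4) shows that $\cH[u_0^\eps]$ is bounded by a constant $H_0$. Let $\cK^\eps_R$ be the set of positive $w\in C([0,T];H^1)\cap L^2(0,T;H^3)$ of unit mass with $w(0)=u_0^\eps$ and
\[
\sup_{t\le T}\cH[w(t)]+\int_0^TD[w]\,dt\le R .
\]

\begin{proposition}\label{prop:energy}
For small $\eps$, the solution is global. For each $A>0$ there are $R$ and $\eps_0$ such that $\PP(u^\eps\notin\cK_R^\eps)\le e^{-A/\eps}$ for $\eps\le\eps_0$. In case (a), $R$ does not depend on $c_F$, and $\eps_0$ depends neither on $A$ nor on $c_F$.
\end{proposition}

\begin{proof}
We write $u=u^\eps$ and $\pi=-u_{xx}+\Psi'(u)$, so that $\pi_x=P_x+\theta\kappa u^{-2}u_x$. After localization, the regularity in Lemma~\ref{lem:AS} allows us to apply It\^o's formula to $\cH$, by mollification in space. Testing the drift with $\pi$ gives
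\[
-D-\theta\kappa\Big(Q+\int F''u^{n-2}u_x^2\Big)-(1+S)\kappa\Big(Q+\int\Psi''u^{n-2}u_x^2\Big).
\]
We add the It\^o-terms from Lemma~\ref{lem:ito} and obtain $d\cH=(-D+I_1+I_2+I_3)\,dt+dM$, where
\begin{align*}
I_1&=-\kappa\Big((S+\theta)Q-\tfrac{(n-2)^2}4\int u^{n-4}u_x^4\Big),\\
I_2&=-\kappa\int(\theta F''+S\Psi'')u^{n-2}u_x^2,\\
0\le I_3&\le C\eps K^5\int\big(u^{n-2}u_x^2+u^n+\Psi''u^n\big),
\end{align*}
and $M$ is a continuous local martingale with $d\langle M\rangle=2\eps\|\Pi_K(u^{n/2}\pi_x)\|^2dt$.

\textbf{Case (a).} Lemma~\ref{lem:sign} and the choice of $\theta$ give $I_1\le0$, and clearly $I_2\le0$.

Ad $I_3$: By Young's inequality and Lemma~\ref{lem:sign},
\[
\int u^{n-2}u_x^2\le\int u^{n-4}u_x^6+\int u^{n-1}\le CD+\int u^{n-1}.
\]
As $0\le n-2<p$, we have $\Psi''u^n\le C(F+1+u^{n-2})$. Unit mass, \eqref{eq:minmax}, and $n<3$ imply $\int(u^{n-2}+u^{n-1}+u^n)\le C(1+\cH)$. Hence $I_3\le C\gamma(D+1+\cH)$, and for small $\eps$
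\begin{equation}\label{eq:dH}
d\cH+\tfrac12D\,dt\le(1+\cH)\,dt+dM .
\end{equation}

Ad $M$: If $\theta>0$, then $n>2$ and
\[
\|\Pi_K(u^{n/2-2}u_x)\|=\tfrac2{n-2}\|\Pi_K(u^{n/2-1})_x\|\le CK\|u^{n/2-1}\| .
\]
Since $\kappa K\le C\gamma$, it follows for small $\eps$ that
\begin{equation}\label{eq:qv}
d\langle M\rangle\le4\eps D\,dt+\eps(1+\cH)\,dt .
\end{equation}
Outside an event of probability at most $e^{-r/(8\eps)}$, the exponential martingale inequality gives $M_t\le r+\frac1{16\eps}\langle M\rangle_t$ for all $t<\tau^*$. Together with \eqref{eq:dH}, \eqref{eq:qv}, and Gronwall's lemma, this yields
\begin{equation}\label{eq:R0}
\cH[u(t)]+\tfrac14\int_0^tD\,ds\le R_0:=(H_0+r+2T)e^{2T}\qquad\text{for }t<\tau^*\wedge T .
\end{equation}
As $r$ and $T$ are arbitrary, \eqref{eq:minmax} and Lemma~\ref{lem:AS} show that $\tau^*=\infty$. The estimate follows with $r=8A$ and $R=5R_0$.

\textbf{Case (b).} We take the same $r$ and $R$. As long as $\cH\le R$, \eqref{eq:minmax} gives
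\begin{equation}\label{eq:m}
u\ge m:=c_Rc_F^{1/(p-2)},\qquad\text{and hence}\quad F''(u)\le C_Rm^{-4}.
\end{equation}
Moreover, $\int u_x^4\le C_R\|u_{xx}\|^2$ and $\|u_{xx}\|^2\le\|u_{xxx}\|^2\le C_Rm^{-8}(1+D)$. Therefore
\[
|I_1|+|I_2|+I_3\le C_R\,\eps K^5m^{-12}(1+D).
\]
The prefactor tends to zero, because $12/(p-2)<4$. So \eqref{eq:dH} holds for small $\eps$ until $\cH$ reaches $R$, and \eqref{eq:qv} holds because $\theta=0$. On the event used above, \eqref{eq:R0} shows that the level $R$ is not reached before time $T$.
\end{proof}

For later use, we note that as $\eps\to0$
\begin{equation}\label{eq:flux}
\sup_{w\in\cK_R^\eps}\|\kappa w^{n-2}w_x\|_T\to0,\qquad\sup_{w\in\cK_R^\eps}\|J_\eps[w]\|_T\le C_R .
\end{equation}
This follows from \eqref{eq:minmax} in case (a), and from \eqref{eq:minmax} and \eqref{eq:m} in case (b).

\subsection{Exponential tightness and upper bound}
\begin{lemma}\label{lem:tight}
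The laws of $u^\eps$ are exponentially tight in $C(\cO_T)$.
\end{lemma}

\begin{proof}
For $k\neq0$, we have
\[
\int u^\eps(t)g_k=\int u_0^\eps g_k+\int_0^t\!\!\int J_\eps[u^\eps]g_k'+M^k_t
\]
with a local martingale $M^k$. On $\{u^\eps\in\cK_R^\eps\}$, the $C^{1/4}$-seminorm in time of the drift is at most $C_R|k|$, by \eqref{eq:flux}. Let us stop $M^k$ when $\cH$ exceeds $R$. Then $d\langle M^k\rangle\le C_R\eps k^2dt$. So $M^k$ is $\sqrt{C_R\eps}\,|k|$ times a Brownian motion with a $1$-Lipschitz time change. Fernique's theorem gives
\[
\PP\big([M^k]_{C^{1/4}}>\Lambda k^2\text{ for some }k\ne0\big)\le C\sum_{k\ne0}e^{-c_R\Lambda^2k^2/\eps}.
\]
Paths which are uniformly bounded in $H^1$ and have equicontinuous Fourier coefficients form a relatively compact subset of $C(\cO_T)$. We conclude by Proposition~\ref{prop:energy}, choosing first $R$ and then $\Lambda$ large.
\end{proof}

\begin{lemma}\label{lem:limit}
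Let $\eps_k\to0$, let $w_k\in\cK_R^{\eps_k}$, and let $w_k\to u$ uniformly. Then $u(0)=u_0$, and $u$ satisfies i) of Definition~\ref{def:adm}. The functions $b^2$ and $u^{n-4}u_x^6$ are integrable on $\{u>0\}$, and $J_{\eps_k}[w_k]\rightharpoonup u^{n/2}b$ in $L^2(\cO_T)$.
\end{lemma}

\begin{proof}
The bound in $L^\infty(0,T;H^1)$ passes to the limit. By Lemma~\ref{lem:sign}, $(w_k^{(n+2)/6})_x$ is bounded in $L^6(\cO_T)$, which gives the integrability of $u^{n-4}u_x^6$. The functions
\[
b_k=w_k^{n/2}\big(\partial_x^3w_k-F''(w_k)\partial_xw_k\big)
\]
are bounded in $L^2(\cO_T)$. On compact subsets of $\{u>0\}$, $F''(w_k)\to0$ uniformly, because $c_F\to0$. Hence $\partial_x^3w_k\rightharpoonup u_{xxx}$ in $L^2$ on such sets, and every weak limit point of $(b_k)$ equals $b$ on $\{u>0\}$. It follows that $b\in L^2$ and $w_k^{n/2}b_k\rightharpoonup u^{n/2}b$. The remaining part of the flux vanishes by \eqref{eq:flux}.
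\end{proof}

\begin{proposition}\label{prop:upper}
For every $u\in C(\cO_T)$,
\[
\lim_{r\to0}\limsup_{\eps\to0}\eps\log\PP(\|u^\eps-u\|_\infty<r)\le-I(u).
\]
\end{proposition}

\begin{proof}
Let $0<A<I(u)$, and take $R$ from Proposition~\ref{prop:energy}. If the $r$-ball around $u$ misses $\cK_R^\eps$ for some $r>0$ and all small $\eps$, its probability is at most $e^{-A/\eps}$. Otherwise Lemma~\ref{lem:limit} applies to $u$. For $\phi\in C^\infty(\cO_T)$, we then set
\begin{align*}
L_\phi(w,J)&=\Big[\int w\phi\Big]_0^T-\iint(w\phi_t+J\phi_x),\\
\Lambda_\phi(w,J)&=L_\phi(w,J)-\|w^{n/2}\phi_x\|_T^2 .
\end{align*}
We claim that $\Lambda_\phi(u,u^{n/2}b)>A$ for some $\phi$. If not, scaling in $\phi$ gives $|L_\phi(u,u^{n/2}b)|\le2\sqrt A\,\|u^{n/2}\phi_x\|_T$. By Riesz' theorem, $L_\phi(u,u^{n/2}b)=\iint u^{n/2}h\phi_x$ for some $h$ which vanishes on $\{u=0\}$ and satisfies $\|h\|_T^2\le4A$. Then $(u,u^{n/2}(b+h))$ is admissible and $I(u)\le A$, a contradiction.

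Fix such a $\phi$. By Lemma~\ref{lem:limit}, there is $r>0$ such that, for small $\eps$, we have $\Lambda_\phi(w,J_\eps[w])\ge A$ for all $w\in\cK_R^\eps$ with $\|w-u\|_\infty<r$. On the other hand, $L_\phi(u^\eps,J_\eps[u^\eps])$ is the terminal value of a local martingale with quadratic variation at most $2\eps\|(u^\eps)^{n/2}\phi_x\|_T^2$. Thus
\[
\mathbb E\exp\big(\Lambda_\phi(u^\eps,J_\eps[u^\eps])/\eps\big)\le1 ,
\]
and the ball has probability at most $2e^{-A/\eps}$.
\end{proof}

\section{Approximation by strictly positive paths}\label{sec:approx}
This section is deterministic. Its goal is the following result.

\begin{proposition}\label{prop:approx}
Let $(u,j)$ be admissible with $u(0)=u_0$. For all small $\delta>0$ there is an admissible pair $(v_\delta,j_\delta)$ with $v_\delta\in C([0,T];H^1)\cap L^2(0,T;H^3)$ such that
\begin{itemize}
\item[i)] $v_\delta\ge c\delta$, $\|v_\delta-u\|_\infty\le C\delta$, and $v_\delta(0)=(1-\delta)u_0+\delta$,
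\item[ii)] $a_\delta:=v_\delta^{-n/2}j_\delta\to a$ and $b_\delta:=v_\delta^{n/2}\partial_x^3v_\delta\to b$ in $L^2(\cO_T)$ as $\delta\to0$,
\item[iii)] $E[v_\delta(t)]\le C$ for all $t\in[0,T]$.
\end{itemize}
Here $c,C>0$ do not depend on $\delta$. If $\min u_0>0$, we may require $v_\delta(0)=u_0$ instead.
\end{proposition}

\subsection{Oscillation lemma and adapted covering}
We fix a small height $\lambda>0$ and pass to the functions
\[
\lambda^{-1}u(\lambda^{-n}t,x),\qquad\lambda^{-n-1}j(\lambda^{-n}t,x).
\]
They form an admissible pair on $\cZ=[0,r_0^4]\times\cO$, where $r_0=(\lambda^nT)^{1/4}<\frac12$. This scaling multiplies the space-time integral of each term in $e$, and also the energy, by $\lambda^{-2}$. Until the scaling is undone in Step~3 below, $(u,j)$ denotes the rescaled pair, $u_0$ its initial value, and constants depend only on $n$.

We equip $\cZ$ with the metric $d((t,x),(s,y))=\max\{|t-s|^{1/4},|x-y|\}$. Its open balls satisfy $|B_r(z)|\le4r^5$ for all $r$, and $|B_r(z)|\ge2r^5$ for $r\le r_0$. For $B\subset\cZ$, we set
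\[
\mu(B):=\iint_{B\cap\{u<2\}}e\,dx\,dt .
\]

\begin{lemma}\label{lem:osc}
There is $c_*\in(0,1)$ with the following property. If $r\le r_0$ and $r\mu(B_r(z))\le c_*$, then $u<2$ on all of $B_{r/2}(z)$, or $u>1$ on all of $B_{r/2}(z)$.
\end{lemma}

\begin{proof}
Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. Since $u_x,j\in L^2$, mollification in space shows that
\[
\partial_t\chi(u)=-(\chi'(u)j)_x+\chi''(u)u_xj .
\]
Where $\chi'(u)$ or $\chi''(u)$ is nonzero, we have $1<u<2$ and $j^2+u_x^6\le Ce$. Let $B=B_s((t',x'))\subset B_r(z)$ with $s\le r$, and put $m(t)=\int\chi(u(t,y))\eta_s(y-x')\,dy$. The inequalities of Poincar\'e and H\"older give
\[
\frac1{|B|}\iint_B|\chi(u)-m|\le Cs^{-4}\iint_B|\chi(u)_x|\le C(s\mu(B))^{1/6}.
\]
The oscillation of $m$ over the time interval of $B$ is at most
\[
Cs^{-2}\iint_B|\chi'(u)j|+Cs^{-1}\iint_B|\chi''(u)u_xj|\le C(s\mu(B))^{1/2}+C(s\mu(B))^{2/3}.
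\]
So the mean oscillation of $\chi(u)$ on $B$ is at most $C(c_*s/r)^{1/6}$.

For $z'\in B_{r/2}(z)$, we sum this bound along the nested balls $B_r(z)\supset B_{r/2}(z')\supset B_{r/4}(z')\supset\cdots$. As $u$ is continuous, $\chi(u(z'))$ differs from the mean of $\chi(u)$ over $B_r(z)$ by at most $Cc_*^{1/6}$. If $c_*$ is small, $\chi(u)$ cannot take both values $0$ and $1$ on $B_{r/2}(z)$.
\end{proof}

\begin{lemma}\label{lem:cover}
There are finitely many points $z_i=(t_i,x_i)$ and radii $r_i\le r_0/20$ with the following properties. We write $B_i=B_{2r_i}(z_i)$ and $B_i^*=B_{7r_i}(z_i)$, and $k\sim i$ if $B_k\cap B_i\ne\emptyset$.
\begin{itemize}
\item[i)] The balls $B_{r_i}(z_i)$ cover $\cZ$, and the $B_i^*$ have bounded overlap.
\item[ii)] If $k\sim i$, then $r_k\le\frac{11}9r_i$ and $B_k\subset B_i^*$. Each $i$ has at most $C$ such neighbors.
\item[iii)] $20r_i\,\mu(B_{20r_i}(z_i))\le c_*$.
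\item[iv)] $\sum_ir_i^{-1}\le C(\mu(\cZ)+r_0^{-2})$.
\end{itemize}
\end{lemma}

\begin{proof}
Define
\[
\rho(z):=\sup\{r\le r_0:\ r\mu(B_r(z))\le c_*\}.
\]
This function is bounded away from zero, because $\mu(\cZ)<\infty$. The map $r\mapsto r\mu(B_r(z))$ is continuous and nondecreasing. Hence $\rho(z)\mu(B_{\rho(z)}(z))\le c_*$, with equality if $\rho(z)<r_0$. The inclusion $B_{\rho(z)-d(z,z')}(z')\subset B_{\rho(z)}(z)$ shows that $\rho$ is $1$-Lipschitz.

We choose a maximal family of disjoint balls $B_{\rho(z_i)/80}(z_i)$ and set $r_i=\rho(z_i)/20$. Then iii) holds. By maximality, each $z$ satisfies
\[
d(z,z_i)<\tfrac1{80}(\rho(z)+\rho(z_i))\le\tfrac12r_i+\tfrac1{80}d(z,z_i)
\]
for some $i$, which gives the covering property. If $k\sim i$, then $|r_k-r_i|\le(r_k+r_i)/10$. So $r_k\le\frac{11}9r_i$ and $2r_i+4r_k<7r_i$. If $z\in B_i^*$, then $r_i$ is comparable to $\rho(z)$. The bounds on overlap and on neighbors now follow by comparing volumes of the disjoint balls.

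Ad iv): At most $C/r_0$ indices satisfy $\rho(z_i)=r_0$, and they contribute at most $Cr_0^{-2}$. We go through the other indices in order of increasing radius. An index $k$ is selected if $B_{20r_k}(z_k)$ is disjoint from the corresponding balls of all indices selected before. Each of these other indices $i$ can then be assigned to a selected $k$ with $r_k\le r_i$ and $d(z_i,z_k)<40r_i$.

Fix $k$ and an integer $m\ge0$. By comparison of volumes, at most $C$ indices assigned to $k$ satisfy $2^m\le r_i/r_k<2^{m+1}$. Summing the geometric series in $m$, we bound the contribution of all these indices by
\[
C\sum_{k\text{ selected}}r_k^{-1}=\frac{20C}{c_*}\sum_{k\text{ selected}}\mu(B_{20r_k}(z_k))\le C\mu(\cZ).\qedhere
\]
\end{proof}

\subsection{Construction of the positive paths}
\begin{proof}[Proof of Proposition~\ref{prop:approx}]
By Lemma~\ref{lem:cover}, there is a smooth partition of unity $(\varphi_i)$ on $\cZ$ with $\operatorname{supp}\varphi_i\subset B_i$, $|\partial_t\varphi_i|\le Cr_i^{-4}$, and $|\partial_x^m\varphi_i|\le Cr_i^{-m}$ for $m\le4$.

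We call $i$ \emph{thin} if $u<2$ on $B_i^*$, and \emph{thick} otherwise. For thick $i$, Lemma~\ref{lem:osc} with $r=20r_i$ gives $u>1$ on $B_i^*$. The union $\cN$ of the $B_i$ with thin $i$ therefore satisfies
\begin{equation}\label{eq:N}
\{u\le1\}\subset\cN\subset\{u<2\}.
\end{equation}

\textbf{Step 1: Local replacements.} To preserve the continuity equation, we modify a potential of $(u,j)$. Let $U$ be a continuous function on $[0,r_0^4]\times\mathbb R$ with $U_x=u$ and $U_t=-j$. On each $B_i^*$ we use a lift to $\mathbb R$. The differences $U_i-U$ below do not depend on the lift.

Let $i$ be thin. At each time, $U$ oscillates by at most $Cr_i$ across $B_i^*$. By Lemma~\ref{lem:cover} iii), its spatial mean varies in time by at most
\[
Cr_i^{-1}\iint_{B_i^*}|j|\le Cr_i^{3/2}\mu(B_i^*)^{1/2}\le Cr_i .
\]
Hence
\begin{equation}\label{eq:oscU}
|U-U(z_i)|\le Cr_i\qquad\text{on }B_i^*.
\end{equation}
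With the kernel $\zeta$ of Lemma~\ref{lem:trace}, we define on $B_i$
\[
U_i:=\begin{cases}
U&\text{if $i$ is thick},\\
U(z_i)&\text{if $i$ is thin and }t_i\ge(2r_i)^4,\\
\zeta_{t^{1/4}}*U(0,\cdot)&\text{if $i$ is thin and }t_i<(2r_i)^4 .
\end{cases}
\]
In the third case $t^{1/4}<3r_i$ on $B_i$, so only values $U(0,y)$ with $|y-x_i|<5r_i$ enter. These points $(0,y)$ lie in $B_i^*$. We apply Lemma~\ref{lem:trace} to the $C^1$-extension of $U(0,\cdot)$ which is affine outside this interval. For all thin $i$, we obtain
\begin{equation}\label{eq:Ui}
\begin{gathered}
|U_i-U(z_i)|\le Cr_i\quad\text{and}\quad|\partial_xU_i|\le C\quad\text{on }B_i,\\
\iint_{B_i}|\partial_tU_i|^2+|\partial_x^4U_i|^2\le C\omega_i,
\end{gathered}
\end{equation}
where $\omega_i$ is the integral of $(u_0')^2$ over $\{x:(0,x)\in B_i^*,\ u_0(x)<2\}$. Now we set
\[
V:=U+\sum_{i\text{ thin}}\varphi_i(U_i-U).
\]
Then $V_x$ and $V_t$ are periodic, and $V=U$ off a compact subset of $\cN$. Moreover $V(0,\cdot)=U(0,\cdot)$, since in the second case $B_i$ does not meet $\{t=0\}$.

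\textbf{Step 2: Estimates on $\cN$.} Let $i$ be thin. On $B_i$ we have
\[
V-U(z_i)=\sum_{k\sim i}\varphi_kf_k,\qquad f_k:=U_k-U(z_i).
\]
Recall that $B_k\subset B_i^*$ and that $r_k$ is comparable to $r_i$. By \eqref{eq:oscU} and \eqref{eq:Ui}, we get $|f_k|\le Cr_k$ and $|\partial_xf_k|\le C$ on $B_k$. Hence there is a constant $L=L(n)\geq 2$ with
\begin{equation}\label{eq:L}
|V_x|\le L-1\qquad\text{on }\cN .
\end{equation}
If $k\sim i$ is thick, then $1<u<2$ on $B_k$, and so
\[
\iint_{B_k}|\partial_tf_k|^2+|\partial_x^4f_k|^2=\iint_{B_k}j^2+u_{xxx}^2\le C\mu(B_k).
\]
For thin $k$, the left-hand side is bounded by \eqref{eq:Ui}. On spatial sections of $B_k$, we use the interpolation inequality
\[
\|\partial_x^mf\|_{L^2}\le C\big(r_k^{-m}\|f\|_{L^2}+r_k^{4-m}\|\partial_x^4f\|_{L^2}\big),\qquad m\le4 .
\]
Since $r_k^{-8}\iint_{B_k}f_k^2\le Cr_k^{-1}$, we find
\[
\iint_{B_i}V_t^2+V_{xxxx}^2\le C\sum_{k\sim i}\big(r_k^{-1}+\mu(B_k)+\omega_k\big).
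\]
Summation over thin $i$ and Lemma~\ref{lem:cover} yield
\begin{equation}\label{eq:key}
\iint_\cN V_t^2+V_{xxxx}^2\le C\Big(\mu(\cZ)+\int_{\{u_0<2\}}(u_0')^2\,dx+r_0^{-2}\Big).
\end{equation}

\textbf{Step 3: Passage to the limit.} The pair $(V_x+L,-V_t)$ solves the continuity equation. Its first component lies between $1$ and $2L$ on $\cN$ by \eqref{eq:L}, and it equals $u+L$ elsewhere. We undo the scaling, divide both components by $1+L\lambda$, and call the result $(v_\delta,j_\delta)$, where
\[
\delta=\frac{L\lambda}{1+L\lambda}.
\]
Let $\cN_\lambda$ be the set $\cN$ in the original variables. Then i) holds, and
\[
v_\delta=(1-\delta)u+\delta,\qquad j_\delta=(1-\delta)j\qquad\text{off }\cN_\lambda .
\]
Estimate \eqref{eq:key} becomes
\[
\iint_{\cN_\lambda}a_\delta^2+b_\delta^2\le C\Big(\iint_{\{u<2\lambda\}}e+\int_{\{u_0<2\lambda\}}(u_0')^2+T^{-1/2}\lambda^{2-n/2}\Big).
\]
The right-hand side tends to zero, because $e=0$ on $\{u=0\}$, $u_0'=0$ a.e.\ on $\{u_0=0\}$, and $n<4$. By \eqref{eq:N}, also $\iint_{\cN_\lambda}a^2+b^2\to0$.

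Off $\cN_\lambda$ we have $u>\lambda$, so $v_\delta/u$ lies between two positive constants there. This quotient tends to $1$ at each point of $\{u>0\}$. Off $\cN_\lambda$, moreover,
\[
a_\delta=(1-\delta)(u/v_\delta)^{n/2}a,\qquad b_\delta=(1-\delta)(v_\delta/u)^{n/2}b ,
\]
and ii) follows by dominated convergence.

In particular, $v_\delta\in L^2(0,T;H^3)$ and $\partial_tv_\delta\in L^2(0,T;H^{-1})$. Hence $v_\delta\in C([0,T];H^1)$, and
\begin{equation}\label{eq:chain}
E[v_\delta(t)]=E[v_\delta(0)]-\int_0^t\!\!\int_\cO a_\delta b_\delta .
\end{equation}
This gives iii). By Lemma~\ref{lem:sign} with $c_F=0$, the pair is admissible.

Finally, let $\min u_0>0$. Then $u\ge c_0>0$ on some interval $[0,t_0]$, and for small $\lambda$ the set $\cN_\lambda$ contains no point with $t\le t_0$. On $[0,t_0]$, we use instead
\[
v_\delta=\Big(1-\frac{\delta t}{t_0}\Big)u+\frac{\delta t}{t_0},\qquad
j_\delta=\Big(1-\frac{\delta t}{t_0}\Big)j+\frac\delta{t_0}\int_0^x(u-1)\,dy .
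\]
Now $v_\delta(0)=u_0$, and the other properties persist.
\end{proof}

\begin{lemma}\label{lem:chain}
Every admissible pair of unit mass satisfies, for all $t\in[0,T]$,
\[
E[u(t)]=E[u(0)]-\int_0^t\!\!\int_\cO ab,\qquad\iint_{\{u>0\}}u^{n-4}u_x^6\le C\|b\|_T^2 .
\]
\end{lemma}

\begin{proof}
Letting $\delta\to0$ in \eqref{eq:chain} gives ``$\le$'' in the first formula, by lower semicontinuity. The same argument for the reversed pair $(u(t-\cdot),-j(t-\cdot))$ gives ``$\ge$''. For the second formula, apply Lemma~\ref{lem:sign} with $c_F=0$ to $v_\delta$ and let $\delta\to0$.
\end{proof}

\section{Lower bound and proof of the main result}\label{sec:lower}
\begin{proposition}\label{prop:lower}
Let $(u,j)$ be admissible with $u(0)=u_0$. For every $r>0$,
\[
\liminf_{\eps\to0}\eps\log\PP(\|u^\eps-u\|_\infty<r)\ge-\tfrac14\|a-b\|_T^2 .
\]
\end{proposition}

\begin{proof}
If $\delta=0$ in (H4), we let $\delta$ stand for $\bar\delta$ in this proof and use the last assertion of Proposition~\ref{prop:approx}. In either case $v_\delta(0)=u_0^\eps$, and
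\begin{equation}\label{eq:scales}
\gamma=\ell^{p+3}\le\ell^5,\qquad\ell\le\delta^3 .
\end{equation}
We set $\bar v=\eta_\ell*v_\delta$, $\bar\jmath=\eta_\ell*j_\delta$, $w=u^\eps$, and $y=w-\bar v$. Then $y$ has mean zero, and $\|y_x(0)\|\le\delta^2$ by (H4). Consider the stopping time
\[
\tau:=T\wedge\inf\{t:\|y_x(t)\|\ge\delta^{3/2}\}.
\]
For $t\le\tau$ and small $\eps$, we have $\|w\|_{H^1}\le C$ and $w\ge c\delta$. For $|x-x'|\le\ell$, we have $|w(t,x)-v_\delta(t,x')|\le\delta^{3/2}+C\ell^{1/2}$, and hence
\begin{equation}\label{eq:ratio}
\frac{w(t,x)}{v_\delta(t,x')}=1+O(\delta^{1/2}).
\end{equation}
On $\{\tau=T\}$, $\|w-u\|_\infty\le C\delta$. So it suffices to bound $\PP(\tau=T)$ from below.

\textbf{Step 1: A feedback control.} We define
\[
G:=\mathbf 1_{t\le\tau}\big(w^{-n/2}\bar\jmath-w^{n/2}\bar v_{xxx}\big),\qquad h:=\Pi_KG .
\]
By \eqref{eq:ratio}, $|G-\eta_\ell*(a_\delta-b_\delta)|\le C\delta^{1/2}\eta_\ell*(|a_\delta|+|b_\delta|)$ for $t\le\tau$. Therefore
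\begin{equation}\label{eq:cost}
\|h\|_T\le\|a-b\|_T+o(1),
\end{equation}
where the error is deterministic. Using $n<3$ and the embedding $H^1\subset L^\infty$, we also get
\[
\|G_x\|\le C\delta^{-5/2}\big(\|\bar\jmath\|_{H^1}+\|\bar v_{xxx}\|_{H^1}\big)\le C\delta^{-4}\ell^{-1}\big(\|a_\delta\|+\|b_\delta\|\big).
\]
Thus $\|G-h\|_T\le CK^{-1}\|G_x\|_T\le C\gamma\delta^{-4}\ell^{-1}$.

By \eqref{eq:cost} and Girsanov's theorem, there is a probability measure $\QQ$ under which $\tilde W=W_K-(2\eps)^{-1/2}\int_0^\cdot h\,dt$ is a Wiener process with the covariance of $W_K$, and
\begin{equation}\label{eq:density}
\frac{d\PP}{d\QQ}=\exp\Big(-\frac1{\sqrt{2\eps}}\int_0^T(h,d\tilde W)-\frac{\|h\|_T^2}{4\eps}\Big).
\end{equation}

\textbf{Step 2: Stability.} Up to time $\tau$, we have
\[
dy+\big(w^ny_{xxx}-w^{n/2}\mathcal R\big)_x\,dt=-\sqrt{2\eps}\,(w^{n/2}d\tilde W)_x,
\]
where
\[
\mathcal R=G-h+\mathbf 1_{t\le\tau}\big(w^{n/2}F''(w)w_x+(1+S)\kappa w^{n/2-2}w_x\big).
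\]
From \eqref{eq:scales}, we infer $\|\mathcal R\|_T\le C\gamma(\delta^{-4}\ell^{-1}+\delta^{-p-2})\le C\ell^2\le C\delta^6$. It\^o's formula and Young's inequality yield
\[
dE[y]+\tfrac12\int w^ny_{xxx}^2\,dt\le\Big(\tfrac12\|\mathcal R\|^2+C\gamma\|w^{n/2}\|_{H^2}^2\Big)dt+d\tilde M
\]
with a local $\QQ$-martingale $\tilde M$. We have $\int w_x^4\le C\|w_{xx}\|^2$, $\|\bar v_{xx}\|\le C/\ell$, and $\|y_{xx}\|\le\|y_{xxx}\|$. Hence
\[
\gamma\|w^{n/2}\|_{H^2}^2\le C\gamma\delta^{-4}(1+\|w_{xx}\|^2)\le C\gamma\delta^{-4}\ell^{-2}+C\gamma\delta^{-7}\int w^ny_{xxx}^2 .
\]
By \eqref{eq:scales}, $\gamma\delta^{-4}\ell^{-2}\le\delta^5$ and $\gamma\delta^{-7}\to0$, so the last term can be absorbed. After localization, we obtain $\mathbb E_\QQ\|y_x(\tau)\|^2\le C\delta^4$. It follows that $\QQ(\tau<T)\le C\delta$.

\textbf{Step 3: Conclusion.} By \eqref{eq:cost}, the stochastic integral in \eqref{eq:density} is bounded in $L^2(\QQ)$. For small $\eps$, the event that it is at most $\eps^{-1/4}$ and that $\tau=T$ has $\QQ$-probability at least $\frac12$. Consequently,
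\[
\PP(\tau=T)\ge\tfrac12\exp\Big(-\eps^{-3/4}-\frac{\|a-b\|_T^2+o(1)}{4\eps}\Big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Global existence is part of Proposition~\ref{prop:energy}. Propositions~\ref{prop:upper} and~\ref{prop:lower} show that, for every $u$, the upper and lower exponential rates of the balls around $u$ both tend to $-I(u)$ as the radius tends to zero. This gives the weak large deviation principle with rate function $I$ \cite[Theorem~4.1.11]{DZ}. By Lemma~\ref{lem:tight} and \cite[Lemma~1.2.18]{DZ}, the full principle holds and the sublevel sets are compact. Formula \eqref{eq:EDP} follows by expanding $\|a-b\|_T^2$ and using Lemma~\ref{lem:chain}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nopot}]
In case (a), the estimates of Proposition~\ref{prop:energy} and Lemma~\ref{lem:tight} are uniform in $c_F\in(0,\gamma]$. Letting $A$ and then $\Lambda$ tend to infinity at fixed $\eps$ gives tightness. For each $\eps$, choose $c_F\le\gamma$ such that the law of $u^\eps$ has Prokhorov distance at most $e^{-1/\eps^2}$ from $\nu_\eps$. Theorem~\ref{thm:main} applies to this choice. Its bounds carry over to $\nu_\eps$ by slightly enlarging closed sets and shrinking balls, because $I$ has compact sublevel sets.
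\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rupture}]
The set $\{\min u<\lambda\}$ is open and contains $\{\min u=0\}$. The set $\{\min u\le\lambda\}$ is closed, and by compactness of sublevel sets the infimum of $I$ over it tends to $V_T$ as $\lambda\to0$. This proves the first assertion.

If $f\in H^1(\cO)$ has unit mass and $f(0)=0$, then
\[
1=\int_0^1(\tfrac12-x)f'\,dx\le\|f'\|/\sqrt{12}.
\]
So $E[f]\ge6$, with equality for $f_*=6x(1-x)$. Since $\frac14(a-b)^2\ge-ab$, Lemma~\ref{lem:chain} gives $I(u)\ge E[u(t)]$ for all $t$. By translation invariance, $V_T\ge6$.

Conversely, we apply Theorem~\ref{thm:main} on $[0,T-1]$ with initial value $f_*$. The rate function attains its infimum, which is zero. So there is an admissible path $w$ with $w(0)=f_*$ and $a=b$. By Lemma~\ref{lem:chain}, its energy is nonincreasing and $\iint b^2\le6$. Moreover, $w\le C$ by \eqref{eq:minmax}, and
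\[
(T-1)E[w(T-1)]^3\le\iint w_x^6\le C\iint_{\{w>0\}}w^{n-4}w_x^6\le C .
\]
Thus $f:=w(T-1)-1$ satisfies $\|f'\|\to0$ as $T\to\infty$. We put $\psi(t)=e^{-(1-t)\partial_x^4}f$ and define
\[
u(t)=1+t\psi(t)\ \text{ on }[0,1],\qquad u(t)=w(T-t)\ \text{ on }[1,T].
\]
On $[0,1]$ we have $|u-1|\le\|f'\|$, and the flux is $-t\psi_{xxx}-\int_0^x\psi$. For large $T$, this part is admissible and costs at most $C\|f'\|^2$. On $[1,T]$ we have $a=-b$, so the cost is $\iint b^2\le6$. As $u(T)=f_*$ has a zero, $V_T\le6+o(1)$.
\end{proof}

\section{Results of calculus related to the correction term}\label{sec:calc}
Throughout this section, $u\in H^3(\cO)$ is strictly positive and $n\in(\frac12,3)$. For $m=1$, the next lemma is the sign property used in \cite{GK1,GK2}. For $m=3$, it gives an inequality of Bernis \cite{Ber}, which the convex potential does not affect.

\begin{lemma}\label{lem:sign}
For $m\in\{1,3\}$, let $Y_m=\int u^{n-4}u_x^{m+3}$. Then
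\[
-\int u^{n-2}u_x^mu_{xxx}\ge\frac{(3-n)(2n+m-4)}{(m+2)^2}\,Y_m .
\]
In particular, $Q[u]\ge\frac{(3-n)(2n-3)}9Y_1$, and $Y_3\le C(n)D[u]$ for every $c_F\ge0$.
\end{lemma}

\begin{proof}
Integration by parts gives $\int u^{n-3}u_x^{m+1}u_{xx}=\frac{3-n}{m+2}Y_m$. By the Cauchy--Schwarz inequality, it follows that
\[
\int u^{n-2}u_x^{m-1}u_{xx}^2\ge\Big(\frac{3-n}{m+2}\Big)^2Y_m .
\]
We insert both relations into
\[
-\int u^{n-2}u_x^mu_{xxx}=m\int u^{n-2}u_x^{m-1}u_{xx}^2+(n-2)\int u^{n-3}u_x^{m+1}u_{xx}
\]
and obtain the first claim. For $m=1$, the left-hand side is $Q[u]$. For $m=3$, we use $F''\ge0$ to bound it by $\int u^{n-2}u_x^3P_x\le Y_3^{1/2}D[u]^{1/2}$.
\end{proof}

\begin{lemma}\label{lem:ito}
Let $\sigma=u^{n/2}$. The sums $N_1=\sum_{|k|\le K}(g_k')^2$ and $N_2=\sum_{|k|\le K}(g_k'')^2$ are constants bounded by $CK^5$, and
\begin{align*}
\eps\sum_{|k|\le K}\int(\sigma g_k)_{xx}^2&=\kappa\Big(Q[u]+\tfrac{(n-2)^2}4Y_1\Big)+\eps\int\big(6N_1\sigma_x^2+N_2\sigma^2\big),\\
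\eps\sum_{|k|\le K}(\sigma g_k)_x^2&=\kappa u^{n-2}u_x^2+\eps N_1u^n .
\end{align*}
\end{lemma}

\begin{proof}
We expand the squares and use
\[
\sum g_k^2=2K+1,\qquad\sum g_kg_k'=\sum g_k'g_k''=0,\qquad\sum g_kg_k''=-N_1 .
\]
It remains to note that $-\int\sigma\sigma_{xx}=\int\sigma_x^2$ and that, pointwise,
\[
\sigma_{xx}^2=\tfrac{n^2}4\Big((u^{n-2}u_x)_xu_{xx}+\tfrac{(n-2)^2}4u^{n-4}u_x^4\Big).\qedhere
\]
\end{proof}

\appendix
\section{An auxiliary result}
\begin{lemma}\label{lem:trace}
Let $\zeta\in C_c^\infty(-1,1)$ be even, with $\int\zeta=1$ and $\int x^2\zeta=0$, and let $\zeta_s=s^{-1}\zeta(\cdot/s)$. If $f\in C^1(\mathbb R)$ and $f''\in L^2(\mathbb R)$, then $f^t=\zeta_{t^{1/4}}*f$ satisfies
\[
\int_0^\infty\!\!\int_{\mathbb R}|\partial_tf^t|^2+|\partial_x^4f^t|^2\,dx\,dt\le C\int_{\mathbb R}|f''|^2\,dx .
\]
\end{lemma}

\begin{proof}
Both derivatives vanish if $f$ is affine. They are obtained from $f''$ by Fourier multipliers of modulus $\frac14t^{-3/4}|\xi|^{-1}|\hat\zeta'(t^{1/4}\xi)|$ and $\xi^2|\hat\zeta(t^{1/4}\xi)|$, respectively. With the substitution $s=t^{1/4}|\xi|$, the squares of these multipliers have the time integrals
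\[
\tfrac14\int_0^\infty s^{-3}|\hat\zeta'(s)|^2ds\qquad\text{and}\qquad4\int_0^\infty s^3|\hat\zeta(s)|^2ds .
\]
These are finite, since $\hat\zeta$ is a Schwartz function and $\hat\zeta'(s)=O(s^3)$ near zero. Plancherel's theorem gives the claim.
\end{proof}

\end{document}
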